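\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{lmodern,cite}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}
\allowdisplaybreaks[1]
\newcommand{\p}{\partial}
\newcommand{\w}{\wedge}
\newcommand{\ve}{\varepsilon}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\sA}{\mathsf A}
\newcommand{\hl}{\hat l}
\newcommand{\hn}{\hat n}
\newcommand{\hm}{\hat m}
\newcommand{\hmb}{\bar{\hat m}}
\newcommand{\ethb}{\bar\eth}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{\bf Asymptotics with a negative cosmological constant:\\ Existence of solutions and the flat limit without peeling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that Newman-Unti data determine a unique conformally smooth solution of the vacuum Einstein equations with a negative cosmological constant. No symmetry, analyticity or smallness of the data is assumed. The estimates are uniform as $\Lambda\to0$, even when the boundary values of the Weyl scalars diverge. As a result, the flat limit is larger than the Newman-Unti solution space: it contains Ricci-flat space-times with any fall-off $\Psi_0=O(r^{-3-\delta})$, $\delta>0$, that is stable under differentiation. The logarithm of $r$ at null infinity comes from a logarithm of $\Lambda$ in the anti-de Sitter boundary data. The statement fails for $\delta=0$.
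\end{abstract}

\section{Introduction}

Gravitational radiation from an isolated system is traditionally described by expansions in $1/r$ along outgoing null hypersurfaces, either for the metric \cite{BBM,Sachs} or in the Newman-Penrose (NP) formalism \cite{NP}. In the Newman-Unti (NU) solution space \cite{NU} the Weyl scalars peel, $\Psi_j=O(r^{j-5})$. This is now known to be too restrictive. The field equations allow $\Psi_0\sim r^{-4}$, accompanied by logarithms \cite{Winicour,CMS}, and such terms are expected in scattering processes \cite{Kehrberger}. The stability theorem for Minkowski space gives only the rate $r^{-7/2}$ \cite{CK}.

The expansions have been extended to $\Lambda\neq0$ \cite{Saw,PST,Mao,CFR,GZ}. Mao \cite{Mao} computed the first orders of the NP solution space with a time-dependent boundary 2-metric and showed that they have a flat limit. He left open the characteristic initial value problem and the role of logarithms. Comp\`ere, Fiorucci and Ruzziconi \cite{CFR} found that the term responsible for the flat-space logarithm must vanish when $\Lambda\ne0$. Campoleoni et al.\ \cite{Campoleoni} recovered the flat $1/r$ expansion from a Laurent expansion in $\Lambda$ of the anti-de Sitter (AdS) stress tensor. Bekaert et al.\ \cite{Bekaert} extended this to free fields in all even dimensions, and explicitly left aside whether the logarithmic terms have an AdS origin. These works deal with formal series.

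Existence theorems are available at fixed $\Lambda$. For $\Lambda=0$ the problem with smooth data on null infinity and a null hypersurface is solved in \cite{Kannar,HVZ}. For $\Lambda<0$ the problem with spacelike initial data is solved in \cite{Friedrich,EK}. With null initial data and an AdS boundary, the results we know concern spherical symmetry \cite{HS,Moschidis} or linear waves \cite{WZ}. The usual metric equations in this gauge are only weakly hyperbolic \cite{GHZ}, although a symmetric hyperbolic NP formulation exists in the interior \cite{Ripley}.

In this paper we solve the characteristic problem of \cite{Mao} for $\Lambda<0$, with estimates that are uniform in $\Lambda$ (Theorem \ref{T1}). We then show that Ricci-flat solutions without peeling, including the logarithmic ones with a finite shear, are limits of AdS solutions that do peel (Theorem \ref{T2}).

Several tools are borrowed. We regard tetrad and connection as one gauge field \cite{MM} and remove its radial growth by a gauge transformation, as is customary in three dimensions \cite{CHD}. The boundary-adapted Bianchi system and the method of propagating constraints are due to Friedrich \cite{Friedrich} and Friedrich and Nagy \cite{FN}. The null initial surface is handled by Rendall's device \cite{Rendall}. Correcting an approximate NP solution by energy estimates is also the strategy of \cite{RT}. Uniformity in $\Lambda$ comes from weighting the Bianchi system with $1/r+|\Lambda|$.

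Section \ref{S2} recalls the NP equations. Section \ref{S3} puts them in regular form and states the existence theorem, which is proved in section \ref{S4}. Section \ref{S5} treats the flat limit, and section \ref{S6} lists open problems. Three appendices contain the computations and estimates.

\section{Review of Newman-Penrose formalism}\label{S2}

We use the conventions of \cite{Mao}. The metric is $g=2ln-2m\bar m$, and $\Lambda$ is one sixth of the usual cosmological constant. The spin coefficients are the values of three one-forms on the tetrad $(l,n,m,\bar m)$:
\[
K:(\kappa,\tau,\sigma,\rho),\qquad \Gamma:(\epsilon,\gamma,\beta,\alpha),\qquad \Pi:(\pi,\nu,\mu,\lambda).
\]
With the same letters for the co-tetrad, set
\begin{equation}\label{curv}
\begin{aligned}
T_l&=dl-(\Gamma+\bar\Gamma)\w l+K\w\bar m+\bar K\w m,\\
T_m&=dm-(\Gamma-\bar\Gamma)\w m+K\w n-\bar\Pi\w l,\\
T_n&=dn+(\Gamma+\bar\Gamma)\w n-\Pi\w m-\bar\Pi\w\bar m,\\
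F_0&=dK-2\Gamma\w K-2\Lambda\, l\w m,\\
F_1&=d\Gamma+K\w\Pi-\Lambda(l\w n-m\w\bar m),\\
F_2&=d\Pi+2\Gamma\w\Pi+2\Lambda\, n\w\bar m .
\end{aligned}
\end{equation}
These are the curvature components of a connection with values in the (A)dS or Poincar\'e algebra. The vacuum NP equations are $T_l=T_m=T_n=0$ and $F_k=W_k$ for $k=0,1,2$, where
\begin{equation}\label{W}
W_k=-\Psi_k\, n\w\bar m-\Psi_{k+1}(l\w n-m\w\bar m)+\Psi_{k+2}\,l\w m .
\end{equation}
They imply the Bianchi equations $(DW)_k=0$, with
\begin{equation}\label{DW}
(DW)_k=dW_k-k\,\Pi\w W_{k-1}+2(k-1)\Gamma\w W_k+(2-k)K\w W_{k+1}.
\end{equation}

We work in NU gauge: $l$ is $du$ as a one-form and $\p_r$ as a vector, and $\kappa=\epsilon=\pi=0$. The angles $x^A$ range over a sphere $S$. Only the boundary values $\alpha^0,\gamma^0,\sigma^0$ of the spin coefficients appear below, so the undecorated Greek letters are free for other uses.

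\section{Solution space}\label{S3}

\paragraph{Regular form of the equations.}
Define five one-forms $\Theta=(e,s,a,h,c)$, with $h$ real, by
\begin{equation}\label{param}
\begin{gathered}
K=e,\qquad m=s+re,\qquad \Gamma=a-\Lambda r\,du,\\
n=dr+h+r(a+\bar a)-\Lambda r^2du,\qquad \Pi=c-2\Lambda r\bar s-\Lambda r^2\bar e .
\end{gathered}
\end{equation}
The NU gauge says that none of them has a $dr$ component. Equation \eqref{param} is a gauge transformation, namely translation by $r$ along $l$. Let $\hat T$ and $\hat F$ denote \eqref{curv} evaluated on $(l,n,m,K,\Gamma,\Pi)=(du,h,s,e,a,c)$. Substitution gives
\begin{equation}\label{Ad}
\begin{gathered}
T_l=\hat T_l,\qquad F_0=\hat F_0,\qquad T_m=\hat T_m+r\hat F_0,\qquad F_1=\hat F_1-\Lambda r\hat T_l,\\
T_n=\hat T_n+r(\hat F_1+\bar{\hat F}_1)-\Lambda r^2\hat T_l,\qquad
F_2=\hat F_2-2\Lambda r\bar{\hat T}_m-\Lambda r^2\bar{\hat F}_0 .
\end{gathered}
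\end{equation}
Now put $x=1/r$, $\Psi_j=x^{5-j}\psi_j$, and
\[
b=a+\bar a+xh,\qquad p=xc-\Lambda\bar s,
\]
\[
L=du,\qquad M=xm=e+xs,\qquad N=x^2n=-dx+xb-\Lambda\,du .
\]
Then $x^2g=2LN-2M\bar M$, and the corresponding tetrad is
\[
\hl=-\p_x,\qquad \hn=\p_u+X^A\p_A+\big(x\,b(\hn)-\Lambda\big)\p_x,\qquad \hm=\hm^A\p_A+x\,b(\hm)\p_x .
\]
Here $X^A$ and $\hm^A$ are smooth algebraic functions of $M$ as long as the angular part of $M\w\bar M$ is nonzero. We then call $M$ nondegenerate.

We have $W_k=x^{2-k}w_k$, where $w_k$ is \eqref{W} written with $\psi_j,L,N,M$. By \eqref{Ad}, the NP equations are equivalent to the vanishing of the two-forms
\begin{equation}\label{E}
\begin{aligned}
E_l&=\hat T_l,& E_m&=\hat T_m+xw_0,& E_n&=\hat T_n+w_1+\bar w_1,\\
E_0&=\hat F_0-x^2w_0,& E_1&=\hat F_1-xw_1,& E_2&=\hat F_2-w_2+\Lambda\bar w_0 .
\end{aligned}
\end{equation}
These are polynomial in $x$ and $\Lambda$. With $v_k=\psi_k\bar M-\psi_{k+1}du$, their $dx$ components give the radial equations
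\begin{equation}\label{rad}
\begin{gathered}
\p_xe=x^2v_0,\qquad \p_xs=-xv_0,\qquad \p_xa=xv_1,\\
\p_xh=-v_1-\bar v_1,\qquad \p_xc=v_2-\Lambda\bar v_0 .
\end{gathered}
\end{equation}
In particular $\p_xM=s$. Appendix \ref{AA} shows that the Bianchi equations become $R_j=H_j=0$ for $j=0,\dots,3$, where
\begin{equation}\label{RH}
\begin{gathered}
R_j=\cD\psi_{j+1}(\hl)-\cD\psi_j(\hmb),\qquad H_j=\cD\psi_j(\hn)-\cD\psi_{j+1}(\hm),\\
\cD\psi_j=d\psi_j-j\,p\,\psi_{j-1}+\big[(2j-4)a+(5-j)b\big]\psi_j-(4-j)\,s\,\psi_{j+1}.
\end{gathered}
\end{equation}

We call a solution \emph{regular} if $M$ and the $\psi_j$ are smooth up to $x=0$ and
\[
m=r\,e^0+\sigma^0\bar e^0+O(r^{-1}),\qquad e^0=e^0_Adx^A\ \text{ nondegenerate}.
\]
These are the fall-off conditions of \cite{Mao}. By \eqref{rad}, $\Theta$ and $x^2g$ are then smooth up to $x=0$. A superscript $0$ denotes the value there, and $\Psi_j^0=\psi_j|_{x=0}$.

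\paragraph{Free data.}
The two lemmas below are proved in Appendix \ref{AB}.

\begin{lemma}\label{L1}
Let $\gamma^0,\sigma^0$ be smooth on $[-T,0]\times S$, and let $e_*$ be a nondegenerate dyad one-form on $S$. There is exactly one $\Theta^0$ with
\[
e^0_u=0,\qquad e^0|_{u=0}=e_*,\qquad s^0=\sigma^0\bar e^0,\qquad a^0_u=\gamma^0
\]
for which $E_l,E_0,E_m,E_1$ pull back to zero on $x=0$. It satisfies
\begin{equation}\label{e0}
\p_ue^0=2\gamma^0e^0+2\Lambda\sigma^0\bar e^0 .
\end{equation}
The pull-backs of $E_n$ and $E_2$ then vanish if and only if
\begin{equation}\label{C}
\Psi_2^0-\bar\Psi_2^0=C_2,\qquad \Psi_3^0+\Lambda\bar\Psi_1^0=C_3,\qquad \Psi_4^0-\Lambda^2\bar\Psi_0^0=C_4,
\end{equation}
where the $C_j$ are determined by $\Theta^0$ and $C_2$ is imaginary. Both $\Theta^0$ and the $C_j$ are smooth in $\Lambda\in\mathbb R$.
\end{lemma}

At $x=0$ the combinations $Y_j=H_j-\Lambda R_{j-1}$, $j=1,2,3$, contain no $x$ derivative. With the $\eth$ operator of \cite{Mao},
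\begin{equation}\label{Y}
\begin{split}
Y_j={}&\big[\p_u+(j+1)\gamma^0+(5-j)\bar\gamma^0\big]\Psi^0_j-\eth\Psi^0_{j+1}-(3-j)\sigma^0\Psi^0_{j+2}\\
&+\Lambda\ethb\Psi^0_{j-1}-(j-1)\Lambda^2\bar\sigma^0\Psi^0_{j-2}.
\end{split}
\end{equation}
Thus $Y_j=0$ are the evolution equations found there.

By \emph{NU data} we mean $e_*,\gamma^0,\sigma^0$, the field $\psi_0$ on $u=0$, and $\Psi_1^0$, $\operatorname{Re}\Psi_2^0$ on the cut $u=x=0$. They determine all fields on $u=0$ near the cut, through \eqref{rad}, \eqref{C} and $R_j=0$.

To control the limit, put
\[
\lambda=-\Lambda\ge0,\qquad \ve=x+\lambda
\]
in a fixed unit of length. For a family of fields labelled by $\lambda$, we write $f=\cO(\ve^q)$ if
\[
|\p_u^i(\ve\p_x)^j\nabla^kf|\le C_{ijk}\,\ve^q\quad\text{for all }i,j,k,
\]
with constants independent of $\lambda$. Here $\nabla$ is a fixed metric connection on the spin-weighted tensor bundles of $S$, and the angular part of $a$ is measured relative to it. We write $\cO(\ve^\infty)$ if the bound holds for all $q$. Fix $0<\delta<1$. The bounds to be propagated are
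\begin{equation}\label{B}
\Theta-\Theta^0=\cO(\ve^\delta),\quad \psi_0=\cO(\ve^{\delta-2}),\quad \psi_1=\cO(\ve^{\delta-1}),\quad \psi_2,\psi_3,\psi_4=\cO(1).
\end{equation}
They allow $\Psi_0^0$ and $\Psi_1^0$ to diverge as $\lambda\to0$.

\begin{lemma}\label{L2}
Fix $e_*,\gamma^0,\sigma^0$, and let $\psi_0=\cO(\ve^{\delta-2})$ on $u=0$. If $x_0$ is small and $0<\lambda\le x_0$, prescribing $\Psi_1^0$ on the cut is equivalent to prescribing $\psi_1$ on the sphere $u=0$, $x=x_0$. Suppose that this value of $\psi_1$ and $\operatorname{Re}\Psi_2^0$ are bounded in $C^\infty(S)$. Then the fields on $u=0$, $x\le x_0$ satisfy \eqref{B} and $\psi_2=\Psi_2^0+\cO(\ve^\delta)$. For $\lambda=0$ the same data determine the fields on $u=0$ uniquely in the class \eqref{B}.
\end{lemma}

For $\lambda=0$, boundary values are understood as limits and the terms with $\Lambda$ in \eqref{C} are dropped. We call a family of data as in Lemma \ref{L2} \emph{admissible}.

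\begin{theorem}\label{T1}
\emph{(i)} For any $\Lambda<0$, smooth NU data determine a unique regular solution near the cut $u=x=0$, on the side $u\le0$.

\emph{(ii)} For any $T>0$ and any admissible family there are $\ve_0,\kappa>0$ with the following property. For all small $\lambda>0$ there is exactly one regular solution with the given data on
\[
\cU_\lambda=\{-T\le u\le0,\ \ x\ge0,\ \ x+\lambda\le\ve_0e^{\kappa u}\}\times S,
\]
and it satisfies \eqref{B} uniformly in $\lambda$.
\end{theorem}

For small $\lambda$ the domains contain a fixed region $-T\le u\le0$, $r\ge r_0$. The boundary metric $-2\Lambda\,du^2-2e^0\bar e^0$ is prescribed, so this is a Dirichlet problem. The evolution is toward earlier retarded time or, after time reversal, toward later advanced time.

\section{Characteristic initial value problem}\label{S4}

We prove part (ii) of Theorem \ref{T1} and obtain part (i) at the end. Extend $\gamma^0,\sigma^0$ smoothly to $u\ge-T-1$, and take $\kappa=3+\sup|b_0|$, where $b_0=\gamma^0+\bar\gamma^0$.

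\paragraph{The reduced system.}
We first solve \eqref{rad} together with
\begin{equation}\label{red}
H_0=0,\qquad H_j+\ve R_{j-1}=0\quad(j=1,2,3),\qquad \ve R_3=0,
\end{equation}
under the boundary conditions
\begin{equation}\label{bc}
\Theta=\Theta^0,\qquad \psi_4=C_4+\lambda^2\bar\psi_0\qquad\text{at }x=0 .
\end{equation}
Introduce
\[
t=-u,\qquad y=\ln\ve,\qquad \varphi=x/\ve=1-\lambda e^{-y},\qquad \tau=y+\kappa t,
\]
\[
\chi_j=\ve^{2-j/2}\psi_j,\qquad \Phi=(e,s,a,\sqrt\ve\,h,c;\ \chi_0,\dots,\chi_4).
\]
Multiply the equation for $\psi_j$ in \eqref{red} by $-\ve^{2-j/2}$. Its principal part becomes
\begin{equation}\label{princ}
(-\hn+\p_y)\chi_j+\sqrt\ve\,\hm\chi_{j+1}+\sqrt\ve\,\hmb\chi_{j-1},
\end{equation}
where $\p_y$ is absent for $j=0$, $\hn$ is absent for $j=4$, and $\chi_{-1}=\chi_5=0$. This is Hermitian. The vector fields are
\[
-\hn=\p_t-\p_y+\big(1-b(\hn)\big)\varphi\p_y-X^A\p_A,\qquad \hm=\hm^A\p_A+b(\hm)\varphi\p_y .
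\]

No negative power of $\ve$ appears in the lower-order terms. Indeed $p=\ve(\varphi c+(1-\varphi)\bar s)$, so a field $\psi_i$ with $i<j$ enters the equation for $\psi_j$ with a factor $\ve^{j-i}$. The radial equations are also regular. With $\tilde v_k=\chi_k\bar M-\sqrt\ve\,\chi_{k+1}du$ they read
\begin{gather*}
\p_ye=\ve\varphi^2\tilde v_0,\qquad \p_ys=-\varphi\tilde v_0,\qquad \p_ya=\sqrt\ve\,\varphi\tilde v_1,\\
(\p_y-\tfrac12)(\sqrt\ve\,h)=-\tilde v_1-\bar{\tilde v}_1,\qquad \p_yc=\tilde v_2+(1-\varphi)\bar{\tilde v}_0 .
\end{gather*}
The reduced system therefore has the form
\begin{equation}\label{sys}
J\p_y\Phi+\sA^\mu Z_\mu\Phi=\mathsf F,\qquad Z=(\p_t,\ \varphi\p_y,\ \nabla).
\end{equation}
The symmetric matrices $\sA^\mu$ and the source $\mathsf F$ are smooth functions of $(x^A,\Phi,\varphi,\sqrt\ve)$. On the blocks (one-forms; $\chi_0$; $\chi_1,\chi_2,\chi_3$; $\chi_4$) we have
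\[
J=\operatorname{diag}(1;-1;0;1),\qquad \sA^t=\operatorname{diag}(0;1;1;0).
\]
Let $\sA^\tau$ be the symbol of \eqref{sys} on $d\tau$. If $|b(\hn)-b_0|\le1$, its diagonal entries are at least $1$ and the others are $O(\sqrt\ve)$. Hence $\sA^\tau\ge\frac12$ for small $\ve$, uniformly in $\lambda$.

The difference $U$ of two fields obeying \eqref{bc} satisfies
\begin{equation}\label{hbc}
U_\Theta=0,\qquad U_{\chi_4}=\bar U_{\chi_0}\qquad\text{at }y=\ln\lambda .
\end{equation}
This gives $\langle U,JU\rangle=0$. The number of conditions equals the number of positive eigenvalues of $J$, so \eqref{hbc} is maximally dissipative.

\paragraph{An approximate solution.}
Write the reduced system in the original variables as
\[
\p_x\Theta=Q_\Theta,\qquad \p_x\psi_4=Q_4,\qquad P_j\psi_j=Q_j\quad(j=0,\dots,3),
\]
where
\begin{align*}
P_0&=\p_u+(xb_0+\lambda)\p_x+\gamma^0+5\bar\gamma^0,\\
P_j&=\p_u+(b_0-1)x\p_x+(j+1)\gamma^0+(5-j)\bar\gamma^0\qquad(j=1,2,3).
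\end{align*}
Define a map $\mathcal I$ as follows. Evaluate the $Q$'s and the term $\lambda^2\bar\psi_0$ of \eqref{bc} on a given field. Then integrate, using \eqref{bc} and the values of $\psi_0,\dots,\psi_3$ on $u=0$ from Lemma \ref{L2}.

Integration from $x=0$ sends $\cO(\ve^{q-1})$ to $\cO(\ve^q)$ for $q>0$. As $u$ increases, the characteristics of $P_j$ stay in $x\ge0$ and obey $|d\ln\ve/du|\le\kappa$. So they reach $u=0$ inside any region $\ve\le{\rm const}\cdot e^{\kappa u}$. The coefficients of $P_j$ in the basis $\p_u,\ve\p_x$ are $\cO(1)$. Hence solving these transport equations preserves every class $\cO(\ve^q)$.

The $Q$'s are linear in the $\psi_i$, $x\p_x\psi_i$ and $\nabla\psi_i$, with coefficients algebraic in $\Theta$. In the class \eqref{B} the coefficients have the following sizes.
\begin{itemize}
\item In $Q_\Theta$ they are $\cO(\ve)$ for $\psi_0$ and $\cO(1)$ otherwise.
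\item In $Q_j$, $j\le3$, they are $\cO(\ve^{j-i})$ for $i<j$, $\cO(\ve^\delta)$ for $i=j$, and $\cO(1)$ for $i>j$.
\item In $Q_4$ they are $\cO(1)$, and only $\psi_2,\psi_3,\psi_4$ occur.
\end{itemize}
It follows that $\mathcal I$ preserves \eqref{B}.

Let $\eta=\delta/4$ and $(n_0,\dots,n_4)=(2-2\eta,\,1-\eta,\,2\eta,\,\eta,\,0)$. Say that a difference of two fields has order $q\ge0$ if its $\Theta$ part is $\cO(\ve^q)$ and its $\psi_j$ part is $\cO(\ve^{q-n_j})$. Any two fields in the class \eqref{B} differ at order $0$. We claim that
\begin{equation}\label{gain}
\mathcal I\ \text{ raises the order of a difference by }\eta .
\end{equation}
For $\Theta$ the gains are at least $2-n_0$, $1-n_1$ and $\delta$, coming from the variation of $\psi_0$, of the other $\psi_i$, and of $M$. For $\psi_j$ with $j\le3$, varying $\psi_j$ gains $\delta$. Varying another $\psi_i$ gains at least $\eta$, because $\eta\le n_i-n_{i+1}\le1-\eta$ for each $i$. Varying $\Theta$ gains $2\eta,3\eta,2\eta,\eta$ for $j=0,1,2,3$. For $\psi_4$, the integral gains $1-2\eta$ and the boundary term gains $2\eta$. This proves \eqref{gain}.

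Let $\Phi^{(n)}$ be the iterates of $(\Theta^0,\psi=0)$. Each is defined for $\ve$ below a bound depending on $n$ but not on $\lambda$. Take a cut-off $\zeta$ equal to $1$ near $0$, and set
\[
\Phi'=\Phi^{(1)}+\sum_{n\ge1}\zeta(\ve/\ve_n)\big(\Phi^{(n+1)}-\Phi^{(n)}\big).
\]
If $\ve_n\to0$ fast enough, $\Phi'-\Phi^{(n)}$ has order $n\eta$ for each $n$. Thus $\Phi'$ satisfies \eqref{B} and solves \eqref{sys} up to $\cO(\ve^\infty)$. It has the required values of $\psi_0,\dots,\psi_3$ on $u=0$ and of $\Theta$ on $x=0$. The condition on $\psi_4$ holds up to $O(\lambda^\infty)$, and we make it exact by adding an $x$-independent term to $\psi_4$. Note that \eqref{B} implies $\Phi'=\cO(1)$.

For $\Phi=\Phi'+U$ the system becomes
\begin{equation}\label{Usys}
J\p_yU+\sA^\mu(\Phi'+U)Z_\mu U=G(U)\,U+f,\qquad f=\cO(\ve^\infty),
\end{equation}
with boundary condition \eqref{hbc}. For small $U$, all derivatives of the coefficients are bounded uniformly in $\lambda$.

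We next arrange that $f$ vanishes to infinite order at $t=0$. Equation \eqref{Usys} determines the Taylor coefficients $\p_t^kU|_{t=0}$ recursively. Their components $\chi_0,\dots,\chi_3$ vanish for $k=0$, and for $k>0$ they are given by the evolution equations. The one-forms, and then $\chi_4$, solve linear ordinary differential equations in $y$, with initial values given by \eqref{hbc}. These equations have coefficients $\cO(1)$ and sources $\cO(\ve^\infty)$. Since
\[
\int_{-\infty}^y e^{C(y-y')}e^{qy'}dy'=\frac{e^{qy}}{q-C}\qquad(q>C),
\]
every Taylor coefficient is $\cO(\ve^\infty)$. A Borel sum in $t$ gives a field of size $\cO(\ve^\infty)$ that satisfies \eqref{hbc}, and we absorb it in $\Phi'$. Now $f$ extends smoothly by zero to $t<0$. By uniqueness for the radial equations, $\Phi'|_{u=0}$ is the field of Lemma \ref{L2}.

\paragraph{Removing the error.}
Cut $f$ off between $t=T$ and $t=T+1$. Extend $\Phi'$ and $\sqrt\ve$ from $\{0\le t\le T,\ \ve\text{ small}\}$ to the half-space $y\ge\ln\lambda$, keeping all derivatives bounded and the values close to their original range. The following lemma is proved in Appendix \ref{AC}.

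\begin{lemma}\label{L3}
There is $\tau_0$, independent of $\lambda$, such that \eqref{Usys} with \eqref{hbc} has a smooth solution for $\tau\le\tau_0$ that vanishes for $t\le0$. For each $q$, every derivative of $U$ in $(t,y,x^A)$ is $O(e^{q\tau})$, uniformly in $\lambda$.
\end{lemma}

Put $\ve_0=e^{\tau_0}$. On $\cU_\lambda$ we have $e^\tau\le e^{\kappa T}\ve$, so $U=\cO(\ve^\infty)$. Hence $\Phi'+U$ solves the reduced system there and satisfies \eqref{B}.

\paragraph{The remaining equations.}
Fix $\lambda>0$. At $x=0$, \eqref{red} gives $Y_1=Y_2=Y_3=0$. Let
\[
z_2=\Psi_2^0-\bar\Psi_2^0-C_2,\qquad z_3=\Psi_3^0+\Lambda\bar\Psi_1^0-C_3 .
\]
By \eqref{Y}, the combinations $Y_2-\bar Y_2$ and $Y_3+\Lambda\bar Y_1$ depend on the $\Psi_j^0$ only through the left sides of \eqref{C}. They vanish identically when \eqref{C} holds, by \eqref{Yid}. Subtracting, and using \eqref{bc}, we find
\begin{align*}
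(\p_u+3\gamma^0+3\bar\gamma^0)z_2&=\eth z_3-\ethb\bar z_3,\\
(\p_u+4\gamma^0+2\bar\gamma^0)z_3&=\lambda\ethb z_2-2\lambda\bar\sigma^0\bar z_3 .
\end{align*}
Since $z_2$ is imaginary, the angular derivatives cancel in the time derivative of $\int_S(\lambda|z_2|^2+2|z_3|^2)$. This energy vanishes at $u=0$, so $z_2=z_3=0$. By Lemma \ref{L1} and \eqref{rad}, all the forms $E$ vanish at $x=0$.

In the interior $E$ has no $dx$ component, by \eqref{rad}. Contracting \eqref{id1} with $\p_x$ and using \eqref{id2} expresses $\p_xE$ linearly in $E,R,H$. Inserting \eqref{red} in \eqref{id3} shows that
\[
(\hn+\ve\hl)R_k-\hm R_{k+1}-\ve\hmb R_{k-1}\qquad(k=0,1,2;\ R_{-1}=R_3=0)
\]
is linear in $E$ and $R$. So $E$ and $\ve^{-k/2}R_k$ solve a homogeneous symmetric hyperbolic system. Its principal part is that of the first and third blocks of \eqref{sys}.

The energy flux through $u=0$ involves only the $R_k$, which vanish there. The flux through $x=0$ involves only $E$, which vanishes there. The flux through $t=T$ is outgoing. Gronwall's inequality in $\tau$ gives $E=R=H=0$, so all NP equations hold.

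\paragraph{Uniqueness and part (i).}
Any other regular solution with the same data satisfies \eqref{sys} and \eqref{bc}, by Lemma \ref{L1}, and agrees with ours on $u=0$. The difference $V$ satisfies \eqref{hbc} and
\begin{equation}\label{diff}
|J\p_yV+\sA^\mu(\Phi)Z_\mu V|\le C|V| .
\end{equation}
The energy estimate gives $V=0$.

For part (i), $\lambda$ is fixed but arbitrary. Near the cut $\varphi$ is small, so $\sA^\tau$ is still positive. Let $\Phi'$ be any smooth extension of the fields on $u=0$ that satisfies \eqref{bc}, and correct its Taylor series in $t$ as above. The local existence theorem quoted in Appendix \ref{AC} solves \eqref{Usys} for $\tau$ slightly larger than $\ln\lambda$. The arguments for the remaining equations and for uniqueness are unchanged. This completes the proof of Theorem \ref{T1}.

\section{Flat limit and logarithms}\label{S5}

Consider a solution with $\Lambda=0$ in NU gauge, defined for $-T\le u\le0$ and large $r$. We call it \emph{weakly regular} if, for some $0<\delta<1$,
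\begin{equation}\label{weak}
\begin{gathered}
m=r\,e^0+\sigma^0\bar e^0+\cO(r^{-\delta}),\qquad \Psi_0,\Psi_1=\cO(r^{-3-\delta}),\\
\Psi_2=\cO(r^{-3}),\qquad \Psi_3=\cO(r^{-2}),\qquad \Psi_4=\cO(r^{-1}),
\end{gathered}
\end{equation}
with $e^0,\sigma^0$ smooth and $e^0=e^0_Adx^A$ nondegenerate. As before, the bounds are required to persist under $\p_u$, $r\p_r$ and $\nabla$. No further expansion is assumed. The case $\delta=\frac12$ has the decay rates of \cite{CK}, and terms $r^{-4}\ln^kr$ in $\Psi_0$ and $\Psi_1$ are allowed for every $k$.

Such a solution has well-defined data. By \eqref{rad}, $\p_x\Theta=\cO(x^{\delta-1})$, so $\Theta$ has a smooth limit $\Theta^0$ and \eqref{B} holds. By $R_1=R_2=R_3=0$, the fields $\psi_2,\psi_3,\psi_4$ have limits too. On a surface of constant $x$ we have $N=xb$, so the terms of \eqref{E} containing $\psi_0$ or $\psi_1$ tend to zero with $x$. Hence $\Theta^0$ is the field of Lemma \ref{L1} and \eqref{C} holds. The data are $e_*,\gamma^0,\sigma^0$, the values of $\operatorname{Re}\Psi_2^0$ and $\psi_1(x_0)$ at $u=0$, and the profile
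\[
\psi^\flat(x)=\psi_0|_{u=0}=\cO(x^{\delta-2}).
\]

\begin{theorem}\label{T2}
\emph{(i)} Every weakly regular Ricci-flat solution is, near null infinity, a limit of regular solutions with $\Lambda<0$ and the same shear $\sigma^0$. Explicitly, replace $\psi^\flat(x)$ by $\psi^\flat(x+\lambda)$ and keep the other data. As $\lambda\to0$, the solutions of Theorem \ref{T1} converge to the given one, with all derivatives, on compact subsets of
\[
\cU_0=\{-T\le u\le0,\ 0<x<\ve_0e^{\kappa u}\}\times S .
\]

\emph{(ii)} Conversely, for any admissible family, each sequence $\lambda\to0$ has a subsequence along which the solutions converge to a weakly regular solution. Every profile $\psi^\flat=\cO(x^{\delta-2})$ occurs in this way, with arbitrary smooth remaining data.
\end{theorem}

\begin{proof}
By \eqref{B} the solutions are bounded in $C^\infty$ on compact subsets of $\cU_0$, and $M$ is uniformly nondegenerate. The same holds on $u=0$, $0<x\le x_0$. So a subsequence converges to a solution with $\Lambda=0$. Since $\Theta^0$ is continuous in $\Lambda$, the limit satisfies \eqref{B} with $\lambda=0$. Together with $\p_xM=s$, this gives \eqref{weak}.

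The family with profile $\psi^\flat(x+\lambda)$ and fixed remaining data is admissible. Each of its limits has profile $\psi^\flat$ and the same remaining data. For $\operatorname{Re}\Psi_2^0$ this uses the estimate on $\psi_2$ in Lemma \ref{L2}. This proves (ii).

For (i), compare such a limit $\Phi$ with the given solution. They agree on $u=0$ by Lemma \ref{L2}. Both are fixed points of $\mathcal I$ at $\lambda=0$, where the proof of \eqref{gain} applies unchanged. Their difference $V$ is therefore $\cO(x^\infty)$. It satisfies \eqref{diff} with a constant uniform down to $x=0$, because both solutions are $\cO(1)$ in the variables $\Phi$. Let $\mathcal E(\tau)$ be the energy of $V$ on a level set of $\tau$ within $0\le t\le T$. Then
\[
\mathcal E(\tau)\le e^{C(\tau-\tau')}\mathcal E(\tau')\qquad(\tau'<\tau).
\]
As $\tau'\to-\infty$, $\mathcal E(\tau')$ decays faster than any exponential, so $V=0$. All subsequences thus have the same limit, and the whole family converges.
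\end{proof}

\paragraph{Origin of the logarithm.}
We can read off the AdS boundary data of the family in Theorem \ref{T2}(i). Take $\gamma^0=0$ for simplicity. By \eqref{rad}, \eqref{e0} and \eqref{B}, the forms $M-e_*$, $a-a^0$ and $b$ are $\cO(\ve)$. The equations $H_0=0$, $R_0=0$ and $Y_1=0$ then give
\[
(\p_u+\lambda\p_x)\psi_0=\cO(\ve^{\delta-1}),\quad \p_x\psi_1=-\ethb\psi_0+\cO(\ve^{\delta-1}),\quad \p_u\Psi_1^0=\lambda\ethb\Psi_0^0+O(1),
\]
where $\ethb$ now refers to $e_*$. Integrating,
\begin{equation}\label{dict}
\Psi_0^0(u)=\psi^\flat\big(\lambda(1-u)\big)+O(\lambda^{\delta-1}),\qquad
\Psi_1^0(u)=\ethb\int_{\lambda(1-u)}^{x_0}\psi^\flat\,dx+O(1).
\end{equation}

Suppose for example that the flat solution has $\Psi_0=\beta r^{-4}+\cO(r^{-4-\nu})$ on $u=0$, with $\nu>0$ and $\beta$ of spin weight 2. Then $\Psi_1=\ethb\beta\,r^{-4}\ln r+O(r^{-4})$ there, while the AdS solutions have
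\[
\Psi_0^0=\frac{\beta}{|\Lambda|(1-u)}+o(|\Lambda|^{-1}),\qquad \Psi_1^0=\ethb\beta\,\ln\frac1{|\Lambda|}+O(1).
\]
The two logarithms have the same coefficient. Both come from $-\ln(x+|\Lambda|)$, which is smooth at $x=0$ for each $\Lambda\neq0$ and equals $\ln r$ at $\Lambda=0$. There is thus no conflict with the absence of logarithms found in \cite{CFR}. If $\beta\ne0$, these boundary data have no Laurent expansion in $\Lambda$, so they lie outside the ansatz of \cite{Campoleoni,Bekaert}.

\paragraph{The condition $\delta>0$ is needed.}
Take $\psi_0=\beta/\ve^2$ on $u=0$, with $\sigma^0$ independent of $\lambda$. At a point of $S$ where $\beta\ne0$, rotate the dyad so that $\beta>0$. Choose a tangent vector $v$ with $\operatorname{Im}e_*(v)=1$. By \eqref{rad}, $\omega=\operatorname{Im}M(v)$ satisfies
\[
\p_x^2\omega=\frac{\beta x}{(x+\lambda)^2}\,\omega,\qquad \omega(0)=1,
\]
with $\p_x\omega(0)$ independent of $\lambda$. By convexity, $\omega\ge\frac12$ on a fixed interval. Integrating twice shows that $\omega(x)$ grows at least like $\ln(1/\lambda)$ for each small $x>0$. So the metric diverges, and both the uniform bounds and Theorem \ref{T2}(ii) fail for $\delta=0$.

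\section{Discussions}\label{S6}

We have shown that for $\Lambda<0$ the NU data parametrize actual solutions of the Einstein equations. The flat limits of admissible families are precisely the Ricci-flat solutions with the fall-off \eqref{weak}. Peeling holds at each $\Lambda<0$, but in the families constructed here it may set in only at $r\gtrsim1/|\Lambda|$.

The following questions are not settled here.
\begin{itemize}
\item Positive $\Lambda$. The equations of section \ref{S3} and Lemma \ref{L1} hold for either sign. For $\Lambda>0$ the energy used for $z_2,z_3$ is indefinite and the boundary is spacelike, so different data are needed.
\item Slower decay. The polyhomogeneous expansions of \cite{CMS} also allow $\Psi_0\sim r^{-3}\ln^kr$. The last example suggests that these require a shear that diverges as $\Lambda\to0$.
\item Infinite time. The interval of retarded time is arbitrary but finite, and $\ve_0$ depends on its length.
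\end{itemize}

\appendix

\section{Useful identities}\label{AA}

No field equation is assumed in this appendix. We write $\doteq$ for equality modulo wedge products of the forms $E,\bar E$ with forms that are smooth up to $x=0$. From \eqref{W},
\begin{equation}\label{alg}
N\w w_k=M\w w_{k+1},\qquad \bar M\w w_k=L\w w_{k+1}\qquad(k=0,1).
\end{equation}
Insert \eqref{param} in \eqref{DW}, and use $dx=-N+xb-\Lambda L$, $e=M-xs$ and \eqref{alg}. The only singular term in $x^{k-2}(DW)_k$ is $\Lambda x^{-1}L\w w_k$, and its coefficient is $-(2-k)+k-2(k-1)=0$. The result is $(DW)_k=x^{2-k}B_k$, with
\begin{equation}\label{Bk}
B_k=dw_k-k\,\Pi'\w w_{k-1}+\big[2(k-1)\Gamma'+b\big]\w w_k+(2-k)K'\w w_{k+1},
\end{equation}
where $K'=-s$, $\Gamma'=a-\frac12b$ and $\Pi'=p$.

The curvature \eqref{curv} is covariantly closed. The covariant derivative of the algebra-valued form with components $(T,F)=(0,W)$ is $(0,DW)$, since its translational part vanishes by \eqref{alg}. Transforming with \eqref{Ad} gives
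\begin{equation}\label{id1}
\hat D(E_l,E_m,E_n,E_0,E_1,E_2)=-(0,\,-xB_0,\,-B_1-\bar B_1,\,x^2B_0,\,xB_1,\,B_2-\Lambda\bar B_0),
\end{equation}
where $\hat D$ is the covariant exterior derivative of the connection $(du,\Theta)$.

Solving \eqref{E} for $d\Theta$ gives
\begin{align*}
dL&\doteq(a+\bar a)\w L+s\w\bar M+\bar s\w M,\\
dM&\doteq(2a+xh)\w M+s\w N+\bar p\w L,\\
dN&\doteq(b+xh)\w N+p\w M+\bar p\w\bar M .
\end{align*}
Using these in \eqref{Bk}, we obtain
\begin{equation}\label{id2}
\begin{split}
B_k&\doteq-\cD\psi_k\w N\w\bar M-\cD\psi_{k+1}\w(L\w N-M\w\bar M)+\cD\psi_{k+2}\w L\w M\\
&=(H_{k+1}L+R_kN)\w M\w\bar M-L\w N\w(H_k\bar M+R_{k+1}M).
\end{split}
\end{equation}
This proves that the Bianchi equations are $R_j=H_j=0$.

Suppose that $E$ pulls back to zero on $x=0$. There $N=-\Lambda L$, so $B_k$ pulls back to $Y_{k+1}\,du\w e\w\bar e$. The third and sixth components of \eqref{id1} then give
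\begin{equation}\label{Yid}
Y_2-\bar Y_2=0,\qquad Y_3+\Lambda\bar Y_1=0 .
\end{equation}

In the same way as for the co-tetrad, one finds
\begin{align*}
dK'-2\Gamma'\w K'&\doteq xw_0-h\w M-\bar c\w L,\\
d\Gamma'+K'\w\Pi'+\tfrac12db&\doteq xw_1+c\w M-\Lambda h\w L,\\
d\Pi'+2\Gamma'\w\Pi'&\doteq xw_2+c\w N-\Lambda h\w\bar M,\\
db&\doteq c\w M+\bar c\w\bar M+h\w(N-\Lambda L).
\end{align*}
Apply the operator in \eqref{Bk} to $B$. The result is the action of these curvatures on $w$. The terms with $c$, with $\bar c$ and with $h$ cancel separately by \eqref{alg}. The rest is
\[
x\big[-k\,w_2\w w_{k-1}+2(k-1)\,w_1\w w_k+(2-k)\,w_0\w w_{k+1}\big]=0 .
\]
So $dB_k$ is linear in $B$ and $E$. Now differentiate \eqref{id2} and remove $dE$ with \eqref{id1}. The coefficient of $L\w N\w M\w\bar M$ gives, for $k=0,1,2$,
\begin{equation}\label{id3}
\hn R_k-\hm R_{k+1}-\hl H_{k+1}+\hmb H_k=\mathcal L_k(E,R,H),
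\end{equation}
where $\mathcal L_k$ is real-linear and algebraic, with coefficients smooth up to $x=0$.

\section{Details in solving the boundary and radial equations}\label{AB}

\begin{proof}[Proof of Lemma \ref{L1}]
All forms are pulled back to $x=0$, and we drop their superscripts. The equation $\hat T_l=0$ says that $a=\gamma^0du-\alpha^0e+\bar\alpha^0\bar e$ for some $\alpha^0$. The $du$ part of $\hat F_0=0$ is the linear equation \eqref{e0}. It preserves nondegeneracy, because $\p_u(e\w\bar e)=2(\gamma^0+\bar\gamma^0)e\w\bar e$. The angular part of $\hat F_0=0$ fixes $\alpha^0$. Differentiating $\hat F_0=0$ and $\hat T_l=0$ gives, for any $h$ and $c$,
\begin{equation}\label{b1}
e\w\hat F_1=\Lambda\,du\w\hat T_m,\qquad (\hat F_1+\bar{\hat F}_1)\w du+e\w\bar{\hat T}_m+\bar e\w\hat T_m=0 .
\end{equation}

Write $h=h_udu+h_1e+\bar h_1\bar e$ and $c=c_udu+c_1e+c_2\bar e$. Up to known terms,
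\begin{align*}
\hat T_m&=\bar h_1\,e\w\bar e+\bar c_1\,du\w\bar e+(\bar c_2-h_u)\,du\w e+\cdots,\\
\hat F_1&=c_2\,e\w\bar e-(c_u+\Lambda h_1)\,du\w e-\Lambda\bar h_1\,du\w\bar e+\cdots.
\end{align*}
Setting the first two components of each line to zero fixes $h_1,c_1,c_2,c_u$. The real part of the third component of $\hat T_m$ fixes $h_u$. The first identity in \eqref{b1} now gives $\hat F_1=0$, and the second gives $\hat T_m=0$.

Differentiating these two equations yields
\[
e\w\hat T_n+\bar{\hat F}_2\w du=0,\qquad e\w\hat F_2=\Lambda\,du\w\hat T_n .
\]
Since $\hat T_n$ is real, there are $C_2,C_3,C_4$, with $C_2$ imaginary, such that
\begin{align*}
-\hat T_n&=C_2\,e\w\bar e+C_3\,du\w e+\bar C_3\,du\w\bar e,\\
\hat F_2&=\Lambda C_2\,du\w\bar e+C_3\,e\w\bar e+C_4\,du\w e .
\end{align*}
On the boundary $w_k=\Lambda\Psi^0_k\,du\w\bar e+\Psi^0_{k+1}e\w\bar e+\Psi^0_{k+2}\,du\w e$. Hence $E_n=E_2=0$ is equivalent to \eqref{C}. We have never divided by $\Lambda$, so everything is smooth in $\Lambda$.
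\end{proof}

\begin{proof}[Proof of Lemma \ref{L2}]
As in \cite{NU,Mao}, the equations on $u=0$ are solved in groups. Each group is a linear system of ordinary differential equations.

The first group is \eqref{rad} for $(e_A,s_A)$. Its coefficients are $\cO(\ve^{\delta-1})$, hence integrable uniformly in $\lambda\ge0$. So these fields differ from their boundary values by $\cO(\ve^\delta)$, and $M$ is nondegenerate for small $x_0$.

The second group consists of \eqref{rad} for $(a_A,h_A)$ and of $R_0=0$, which reads
\[
-\p_x\psi_1=\hmb{}^A\big[\p_A\psi_0+xb_A\p_x\psi_0+(5b_A-4a_A)\psi_0-4s_A\psi_1\big].
\]
Use the norm $\|\psi_1\|=\sup\ve^{1-\delta}|\psi_1|$. Integrating from $x=0$ bounds $a_A-a_A^0$ and $x(h_A-h_A^0)$ by $C\ve^{1+\delta}\|\psi_1\|$. The right side is then a known term of size $\cO(\ve^{\delta-2})$, plus a term linear in $\psi_1$ and bounded by $C\ve^{\delta-1}\|\psi_1\|$. Integrate from $x_0$ and use $\ve\le2x_0$. This gives a linear integral equation whose operator has norm $O(x_0)$. For small $x_0$ it has a unique solution of bounded norm.

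Angular derivatives of $\psi_1$ satisfy equations with the same operator, and radial derivatives are read from the differential equations. So $\psi_1=\cO(\ve^{\delta-1})$. For $\lambda>0$ the initial value problem from $x=0$ is also uniquely solvable, which proves the equivalence of the two prescriptions.

By \eqref{C}, the values of $\psi_2,\psi_3,\psi_4$ on the cut are now bounded. The remaining groups are $(\psi_2,c_A)$, then $\psi_3$, then $\psi_4$, and finally the $du$ components of $\Theta$. All their coefficients and sources are $\cO(\ve^{\delta-1})$. They are integrated from $x=0$ like the first group.
\end{proof}

\section{Energy estimates}\label{AC}

We prove Lemma \ref{L3}. We use the following local existence theorem \cite{Gues,Secchi}, in the smooth form employed in \cite{Friedrich,FN}. Consider a quasilinear symmetric hyperbolic system with smooth coefficients and a linear maximally dissipative boundary condition, and suppose that the boundary matrix has constant rank on the boundary. Then smooth initial data satisfying the corner conditions to all orders have a unique smooth solution for a short time. In our case the time is $\tau$ and the boundary matrix is the constant $J$. We start from $U=0$ at $\tau=\ln\lambda$, before which $f$ vanishes.

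Let $\Omega_\tau=\{y\ge\ln\lambda,\ y+\kappa t\le\tau\}\times S$ and
\[
\|V\|_{k,\tau}^2=\sum_{|\alpha|\le k}\|Z^\alpha V\|^2_{L^2(\Omega_\tau)} .
\]
The Gagliardo-Nirenberg inequalities for the fields $Z$ \cite{Gues} give, for $\sum_i|\alpha_i|\le k$,
\begin{equation}\label{GN}
\Big\|\prod_iZ^{\alpha_i}V_i\Big\|_{0,\tau}\le C\sum_i\|V_i\|_{k,\tau}\prod_{j\ne i}\|V_j\|_{L^\infty(\Omega_\tau)} .
\end{equation}
Sobolev's inequality gives
\begin{equation}\label{Sob}
\|V\|_{L^\infty(\Omega_\tau)}\le C\big(\|V\|_{3,\tau}+\|\p_yV\|_{2,\tau}\big).
\end{equation}
The constants do not depend on $\lambda$ or $\tau$, since changing these only translates $\Omega_\tau$ and $\varphi$.

Suppose that a smooth solution exists on $\Omega_{\tau_1}$, where $\tau_1$ is below a fixed negative number, and that
\begin{equation}\label{boot}
|U|+|ZU|+|\p_yU|\le\vartheta .
\end{equation}
Here $\vartheta$ is fixed so small that $M$ is nondegenerate and $\sA^\tau\ge\frac12$. All constants below are independent of $\lambda$ and $\tau_1$.

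Let $V$ vanish for $\tau\le\ln\lambda$, satisfy \eqref{hbc}, and solve $J\p_yV+\sA^\mu Z_\mu V=\mathsf g$. Integrating the energy identity over $\Omega_\tau$ gives
\begin{equation}\label{en}
\frac d{d\tau}\|V\|_{0,\tau}^2\le C\big(\|V\|_{0,\tau}^2+\|\mathsf g\|_{0,\tau}^2\big).
\end{equation}
Since $\sA^t\ge0$, the same estimate holds on the part $t\le0$, and it gives $U=0$ there.

Call $V$ \emph{negligible} if $\|V\|_{k,\tau}\le C_{k,q}e^{q\tau}$ for all $k,q$ and all $\tau\le\tau_1$. The source $f$ is negligible, because $\ve\le e^\tau$ on its support.

\emph{Derivatives along $Z$.} The fields $Z$ preserve \eqref{hbc}. The only nonzero commutator with $J\p_y$ is $[\varphi\p_y,J\p_y]=-\varphi'J\p_y$, and $J\p_yU$ can be replaced using \eqref{Usys}. The other commutators are bounded by \eqref{GN} and \eqref{boot}. So \eqref{en} gives
\[
\frac d{d\tau}\|U\|_{k,\tau}^2\le C_k\big(\|U\|_{k,\tau}^2+\|f\|_{k,\tau}^2\big).
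\]
For $2q>C_k$ it follows that
\[
\|U\|^2_{k,\tau}\le C\int_{-\infty}^\tau e^{C_k(\tau-\tau')}e^{2q\tau'}d\tau'\le C'e^{2q\tau}.
\]
Thus $U$ is negligible.

\emph{Normal derivatives.} Split $U=(U',U'')$, where $U''$ consists of the components $\chi_1,\chi_2,\chi_3$. Assume that $\p_y^jU$ is negligible for $j<i$. By \eqref{Sob}, all $Z^\alpha\p_y^jU$ with $j\le i-2$ are bounded.

The products that arise on applying up to $i$ normal derivatives to \eqref{Usys} are estimated as follows. For $i\ge3$, at most one factor has more than $i-2$ normal derivatives, and the other factors are bounded. For $i=2$, the only exception is a product of two factors $Z^\alpha\p_yU$, which is covered by \eqref{GN} and \eqref{boot}. For $i=1$, \eqref{GN} and \eqref{boot} cover all products.

Since $J$ is invertible on $U'$, applying $\p_y^{i-1}$ to \eqref{Usys} shows that $\p_y^iU'$ is negligible. Next apply $Z^\alpha\p_y^i$ to the rows belonging to $U''$, and move the terms $Z\p_y^iU'$ to the source. This block is symmetric, has positive $\sA^\tau$, and has $J=0$. So \eqref{en} holds for it without a boundary condition, and
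\[
\frac d{d\tau}\|\p_y^iU''\|_{k,\tau}^2\le C_{i,k}\|\p_y^iU''\|_{k,\tau}^2+C_{i,k,q}\,e^{2q\tau}.
\]
Hence $\p_y^iU''$ is negligible, which completes the induction.

\emph{Continuation.} By \eqref{Sob}, every derivative of $U$ is $O(e^{q\tau})$. In particular the left side of \eqref{boot} is at most $Ce^\tau$. Choose $\tau_0$ with $Ce^{\tau_0}\le\vartheta/2$. If a solution obeying \eqref{boot} exists for $\tau<\tau_1\le\tau_0$, it extends smoothly to $\tau=\tau_1$ and satisfies the corner conditions there. The local existence theorem continues it, and \eqref{boot} persists. The solution therefore exists up to $\tau_0$, which proves Lemma \ref{L3}.

\end{document}
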